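\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Entropy analysis of the low Mach number limit for global weak solutions
of the Navier--Stokes equations with variable density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the incompressible Navier--Stokes equations with variable density as
the low Mach number limit of global weak solutions of the compressible equations
with transported entropy. The data are large and ill--prepared, the density
ratio is arbitrary, and the density has no regularity. The analysis uses the classical energy, which, like
the entropy of the artificial compressibility model, is the sum of a
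kinetic and an acoustic energy, and it covers that model as well. We show that
sound survives the limit only if the limit density supports a standing wave with
finite viscous dissipation. We exclude such waves in the plane for all densities
that approach a constant in $L^{3/2}$, and for immiscible fluids with merely
measurable interfaces, both in $\R^3$ and in containers with a flat or
cylindrical piece of wall. We also exclude them for Baire--generic densities in
every domain, including the periodic box. In all these cases the velocity
converges strongly, locally in space, on the whole time interval.

\medskip\noindent
\textbf{Keywords} Navier--Stokes $\cdot$ Low Mach number limit $\cdot$ Variable
density $\cdot$ Artificial compressibility $\cdot$ Weak solutions.
\end{abstract}

\section{Introduction}\label{sec:intro}

In this work we justify the incompressible Navier--Stokes Equations (NSE) with
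variable density as a limit of compressible flows, for large data and arbitrary
times. These equations are the basic model for immiscible and stratified fluids.
They follow from a formal low Mach number expansion, and they have global weak
solutions \cite{Lions1}. So does the compressible system with transported
entropy from which the expansion starts \cite{Lions2,Maltese}. The problem is to
show that the solutions of the second system converge to those of the first.

When the limit density is constant, the weak theory goes back to Lions and
Masmoudi \cite{LM}. The velocity converges strongly if sound is radiated to
infinity \cite{DG} or damped at a wall \cite{DGLM}. Later extensions allow small
entropy variations, or a limit density equal to a given equilibrium profile
\cite{FN,Masmoudi,FKNZ}. In all of them the acoustic operator is known in
advance. With entropy variations of order one it is $\dv(\rho^{-1}\nabla)$,
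where $\rho$ is an unknown of the flow. M\'etivier and Schochet \cite{MS} and
Alazard \cite{Alazard} treated this situation for smooth solutions and short
times. Danchin and Mucha \cite{DM} reached the variable density equations by a
different limit, that of infinite bulk viscosity. For periodic flows, the formal
expansion in \cite{BDGL} predicts that sound can leave an extra force in the
limit. We know of no convergence theorem for global weak solutions with fixed
viscosities and a transported density contrast of order one. The obstacle is
that $\rho$ is then only bounded and measurable, so that the usual dispersive
estimates and boundary layer expansions are not available.

A related entropy analysis is that of Manzanero et al.\ \cite{Manzanero}
for the NSE with variable density and artificial compressibility. They showed
that $\frac12\rho|u|^2+\frac12M^2p^2$ is a mathematical entropy, and they used
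it to construct a stable discontinuous Galerkin scheme. We write the
compressible system in the same variables, in which its classical energy takes
the same form. Two features of this entropy matter here. Its balance involves no
derivative of the density. Moreover, viscosity controls the gradient of the
\emph{entropy variable} $u$, whereas the pressure gradient drives the
\emph{conservative variable} $\rho u$. A sound wave that survives must therefore
have a velocity $w\in H^1$ for which $\rho w$ is a gradient.

The main new observation is that these two requirements are rigid. If $\rho$
takes countably many values, they force $w$ itself to be irrotational, however
rough the interfaces are. The density then moves from the principal part of the
acoustic equation into a potential, where roughness is harmless. In the plane we
achieve the same for general densities by a quasiconformal change of variables.
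Freezing the acoustic operator in time and appealing to the absence of
eigenfunctions is an idea of \cite{MS}, and the role of an overdetermined
eigenvalue problem at no--slip walls was found in \cite{DGLM}. General
densities in three dimensions, including smooth ones, are not covered by our
result.

Sec.~\ref{sec:gov} contains the equations, their entropy analysis and the
statement of the result. We identify the limit density in
Sec.~\ref{sec:density}. In Sec.~\ref{sec:acoustic} we reduce the convergence to
the absence of standing waves, which we prove in Sec.~\ref{sec:waves} and
Appendix~\ref{app:plane}.

\section{Governing equations. Entropy analysis}\label{sec:gov}

Let $d\in\{2,3\}$ and $T<\infty$. The domain $\Omega$ is either a connected open
subset of $\R^d$ with no--slip walls, possibly $\R^d$ itself, or the torus
$\R^d/\mathbb Z^d$. Densities and velocities are extended by zero outside
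$\Omega$, and $B$ denotes an arbitrary ball. In the periodic case both $\R^d$
and $B$ stand for the torus, and $H^1_0=H^1$. We write $\curl w=0$ when
$\partial_iw_j=\partial_jw_i$ for all $i,j$.

The density $\rho$, the velocity $u$ and the pressure variable $p$ satisfy
\begin{subequations}\label{eq:sys}
\begin{align}
\rho_t+\dv(\rho u)&=0,\label{eq:mass}\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P&=\dv\mathsf S+\rho g,\label{eq:mom}\\
M^2p_t+\dv(Zu)&=0.\label{eq:press}
\end{align}
\end{subequations}
Here $M\in(0,1]$ is the Mach number, and $g$ is a bounded force with bounded
support. The viscous stress is
$\mathsf S=\mu(\nabla u+\nabla u^T)+\mu'(\dv u)I$, with constants $\mu>0$ and
$\mu+\mu'\ge0$. We consider two closures.
\begin{enumerate}
\item[(A)] \emph{Artificial compressibility}, as in \cite{Manzanero}: $Z=1$ and
$P=p$.
\item[(C)] \emph{Compressible gas with transported entropy}:
\[
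Z=1+M^2p,\qquad P=\frac{Z^\gamma-1}{\gamma M^2},\qquad \gamma>\frac32 .
\]
In this case \eqref{eq:press} reads $Z_t+\dv(Zu)=0$, and the potential
temperature $Z/\rho$ is carried by the flow.
\end{enumerate}
In both cases the formal limit as $M\to0$ is
\begin{equation}\label{eq:limit}
\rho_t+\dv(\rho u)=0,\qquad
(\rho u)_t+\dv(\rho u\otimes u)+\nabla\Pi=\mu\Delta u+\rho g,\qquad \dv u=0 .
\end{equation}

\subsection{Entropy and entropy variables}

The mathematical entropy is $\E=\frac12\rho|u|^2+\E_a$, with acoustic part
\[
\E_a=\tfrac12M^2p^2\ \ \text{for (A)},\qquad
\E_a=\frac{H(Z)}{M^2}\ \ \text{for (C)},\qquad
H(Z)=\frac{Z^\gamma-1-\gamma(Z-1)}{\gamma(\gamma-1)} .
\]
The two expressions agree to leading order in $M$, and they coincide when
$\gamma=2$. The entropy variables, that is, the derivatives of $\E$ with respect
to $(\rho,\rho u,p)$, are $(-\frac12|u|^2,\,u,\,\partial_p\E_a)$. We divide
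\eqref{eq:press} by $M^2$, contract the system with these variables, and use
$ZH'-H=(Z^\gamma-1)/\gamma$. For smooth solutions this gives
\begin{equation}\label{eq:entropy}
\E_t+\dv\Big(\big(\tfrac12\rho|u|^2+\kappa\E_a+P\big)u-\mathsf Su\Big)
=-\mathsf S:\nabla u+\rho g\cdot u,
\end{equation}
with $\kappa=0$ for (A) and $\kappa=1$ for (C). The entropy also controls the
nonlinear part of the pressure, since
\begin{equation}\label{eq:P}
P-p=0\ \ \text{for (A)},\qquad P-p=(\gamma-1)\E_a\ \ \text{for (C)} .
\end{equation}

\subsection{Weak solutions and statement of the result}

Fix $0<a<b$. The initial data $(\rho^0,m^0,p^0)$ satisfy
$aZ^0\le\rho^0\le bZ^0$ and have finite total entropy
$\bar\E^0=\int_\Omega\big(|m^0|^2/(2\rho^0)+\E_a(p^0)\big)\dd x$. We call
$(\rho,u,p)$ a weak solution if it has three properties.
\begin{enumerate}
\item The velocity lies in $L^2(0,T;H^1_0(\Omega))$, the total entropy
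$\bar\E=\int_\Omega\E\dd x$ lies in $L^\infty(0,T)$, and $aZ\le\rho\le bZ$ in
$\Omega$.
\item Eqs.~\eqref{eq:sys} hold weakly with the given data. The test functions
lie in $C_c^\infty([0,T)\times\R^d)$ for \eqref{eq:mass}, and in
$C_c^\infty([0,T)\times\Omega)$ for the other two equations.
\item For almost every $t$, the integrated form of \eqref{eq:entropy} holds as
an inequality,
\begin{equation}\label{eq:ineq}
\bar\E(t)+\int_0^t\!\!\int_\Omega\mathsf S:\nabla u
\le\bar\E^0+\int_0^t\!\!\int_\Omega\rho g\cdot u .
\end{equation}
\end{enumerate}
For (C), the bound $aZ\le\rho\le bZ$ is the maximum principle for the potential
temperature. Solutions are constructed in \cite{Maltese} for every $\gamma>3/2$
in smooth bounded domains of $\R^3$. For (A), the bound is an assumption on the
solutions. We do not address existence, and we do not use how the solutions were
obtained.

We call a density \emph{discrete} if, outside a null set, it takes at most
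countably many values. This describes any number of immiscible fluids that
occupy arbitrary measurable sets. We also need a condition on the walls.
\begin{enumerate}
\item[(W)] In some ball centred on $\partial\Omega$, the boundary is a $C^2$
hypersurface $\Gamma$ with $\Omega$ on one side, and some rigid velocity field
$\xi(x)=\xi_0+Wx$, $W^T=-W$, is tangent to $\Gamma$. Either $\xi$ is a nonzero
constant, or $\overline\Omega$ is not invariant under the flow of $\xi$.
\end{enumerate}
Any domain with a flat or cylindrical piece of wall, however small, satisfies
(W). Finally, let $\mathcal D$ be the set of measurable functions
$\Omega\to[a,b]$, with the complete metric of convergence in $L^1(\Omega\cap B)$
for every $B$.

\begin{theorem}\label{thm}
Let $M_n\to0$, and let $(\rho_n,u_n,p_n)$ be weak solutions for either closure.
Assume that $\bar\E_n^0\to E_0<\infty$, and that $\rho_n^0\to\rho^0$ and
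$m_n^0\to m^0$ in distributions. Assume also one of the following:
\begin{enumerate}
\item[(i)] $\Omega=\R^2$, and $\rho^0-\rho_\infty\in L^{3/2}(\R^2)$ for a
constant $\rho_\infty$.
\item[(ii)] $\Omega=\R^3$, $\rho^0$ is discrete, and
$\rho^0-\rho_\infty\in L^2(\R^3)$ for a constant $\rho_\infty$.
\item[(iii)] $\Omega$ satisfies {\rm(W)}, and $\rho^0$ is discrete.
\item[(iv)] $\Omega$ is arbitrary, and $\rho^0$ belongs to the dense $G_\delta$
set $\mathcal G\subset\mathcal D$ of Sec.~\ref{sec:generic}, which depends only
on $\Omega$, $T$, $a$ and $b$.
\end{enumerate}
Then, along a subsequence, $u_n\rightharpoonup u$ in $L^2(0,T;H^1_0)$,
$\rho_n(t)\rightharpoonup\rho(t)$ in $L^{3/2}(B)$ uniformly in $t$, and
\begin{equation}\label{eq:strong}
u_n\to u\quad\text{strongly in }L^2((0,T)\times B)
\end{equation}
for every $B$. The limit satisfies $a\le\rho\le b$ in $\Omega$ and is a weak
solution of \eqref{eq:limit} with data $(\rho^0,m^0)$, the momentum equation
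being tested with solenoidal fields. For almost every $t$,
\begin{equation}\label{eq:limenergy}
\frac12\int_\Omega\rho|u|^2(t)+\mu\int_0^t\!\!\int_\Omega|\nabla u|^2
\le E_0+\int_0^t\!\!\int_\Omega\rho g\cdot u .
\end{equation}
\end{theorem}

The initial velocity need not be solenoidal, and the initial acoustic energy may
be of order one. If $E_0=\int|m^0|^2/(2\rho^0)$, then \eqref{eq:limenergy} is
the energy inequality of \cite{Lions1}.

\subsection{Bounds uniform in the Mach number}\label{sec:bounds}

Let $r=2$ for (A) and $r=\min(\gamma,2)$ for (C), so that $r>3/2$. For $Z\ge0$,
\begin{equation}\label{eq:H}
H(Z)\ge c\min\big(|Z-1|^2,|Z-1|^r\big),\qquad\text{and hence}\qquad
|Z-1|\le C\big(H^{1/2}+H\big).
\end{equation}
The mass in the support of $g$ is thus at most $C(1+\bar\E_n)$. By the
Cauchy--Schwarz inequality, so is $\int\rho_ng\cdot u_n$. For $u\in H^1_0$,
integration by parts gives $\int\mathsf S:\nabla u\ge\mu\|\nabla u\|_2^2$.
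Gronwall's lemma applied to \eqref{eq:ineq} then bounds $\bar\E_n$ in
$L^\infty(0,T)$ and $\nabla u_n$ in $L^2$. With \eqref{eq:H} we get
\begin{equation}\label{eq:Z}
Z_n\to1\ \text{ in }L^\infty(0,T;L^r(\Omega\cap B)),\qquad
M_np_n\ \text{ is bounded in }L^\infty(0,T;L^1(\Omega\cap B)).
\end{equation}

The set where $Z_n<1/2$ has measure at most $CM_n^2$, and $\rho_n\ge a/2$ in the
rest of $\Omega$. Since $H^1(\R^d)\subset L^6$,
\begin{equation}\label{eq:L2}
\|u_n(t)\|_2^2\le C+CM_n^{4/3}\|u_n(t)\|_{H^1}^2 .
\end{equation}
Therefore $u_n$ is bounded in $L^2(0,T;H^1_0)$. We fix a subsequence with
$u_n\rightharpoonup u$. Eqs.~\eqref{eq:press} and \eqref{eq:Z} give $\dv u=0$.

Lastly, we write \eqref{eq:mom} and \eqref{eq:press} as an acoustic system,
\begin{equation}\label{eq:acoustic}
\partial_t(\rho_nu_n)+\frac1{M_n}\nabla(M_np_n)=F_n,\qquad
\partial_t(M_np_n)+\frac1{M_n}\dv(Z_nu_n)=0,
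\end{equation}
where $F_n=\dv(\mathsf S_n-\rho_nu_n\otimes u_n)-\nabla(P_n-p_n)+\rho_ng$. By
\eqref{eq:P} and the bounds above, the pairings of $F_n$, $\rho_nu_n$ and
$M_np_n$ with any fixed test function in $C_c^\infty(\Omega)$ are bounded in
$L^2(0,T)$.

\section{Limit of the density}\label{sec:density}

We use the following results of DiPerna and Lions \cite{DL}. A solenoidal field
$u\in L^2(0,T;H^1(\R^d))$ has a flow $X_t$ that preserves the Lebesgue measure
and is invertible up to null sets. For $f\in L^\infty$, the function
\[
\mathcal T^u_tf=f\circ X_t^{-1}
\]
is the only bounded weak solution of $\sigma_t+\dv(\sigma u)=0$ with datum $f$,
and it is continuous in time with values in $L^2(B)$. If $u$ vanishes outside
$\Omega$, then $1_\Omega$ is a steady solution, so that the flow preserves
$\Omega$.

We need a stability property. Let $u_n\rightharpoonup u$ in $L^2(0,T;H^1)$, with
$\dv u=0$, and let $\sigma_n$ be weak solutions of the continuity equation with
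velocity $u_n$, taken weakly continuous in time. Assume that
$|\sigma_n|\le C+e_n$ with $e_n\to0$ in $L^\infty(0,T;L^r(B))$, and that
$\sigma_n(0)\rightharpoonup f$ in $L^r(B)$, for every $B$. We show that
\begin{equation}\label{eq:stab}
\sigma_n(t)\rightharpoonup\mathcal T^u_tf\quad\text{in }L^r(B),
\text{ uniformly in }t\in[0,T].
\end{equation}

The fluxes $\sigma_nu_n$ are bounded in $L^2(0,T;L^1(B))$, so the pairings of
$\sigma_n$ with test functions are equicontinuous in time. Any subsequence
therefore has a further subsequence that converges, in the sense of
\eqref{eq:stab}, to a bounded function $\sigma$. The exponent $r'$ conjugate to
$r$ is less than $3$, so the embedding $W^{1,3/2}(B)\subset L^{r'}(B)$ is
compact. Hence
\begin{equation}\label{eq:dual}
\sup_t\Big|\int_B(\sigma_n-\sigma)(t)\,\psi\Big|
\le\eta_n\|\psi\|_{W^{1,3/2}(B)}\quad\text{for all }\psi,
\qquad\text{with }\eta_n\to0 .
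\end{equation}
We take $\psi=u_n(t)\cdot\varphi$, with $\varphi$ a test field, and find that
$\sigma_nu_n\to\sigma u$ in distributions. Thus $\sigma$ is a bounded solution
with velocity $u$ and datum $f$, and uniqueness gives \eqref{eq:stab}.

Since $0\le\rho_n\le bZ_n$, this applies to $\sigma_n=\rho_n$. We conclude that
\eqref{eq:stab} and \eqref{eq:dual} hold with the limit
\begin{equation}\label{eq:rho}
\rho(t)=\rho^0\circ X_t^{-1}.
\end{equation}
In particular $a\le\rho(t)\le b$ in $\Omega$. If $\rho^0$ is discrete, or if
$\rho^0-\rho_\infty\in L^q$, then the same is true of $\rho(t)$ for every $t$.

\section{Acoustic analysis}\label{sec:acoustic}

Let $\varrho\in\mathcal D$. We call $w\in H^1_0(\Omega;\R^d)$ a \emph{standing
wave} for $\varrho$ if
\begin{subequations}\label{eq:wave}
\begin{align}
&\int_\Omega\varrho w\cdot\varphi=0
\quad\text{for every solenoidal }\varphi\in C_c^\infty(\Omega;\R^d),
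\label{eq:wave1}\\
&\nabla\dv w+\lambda\varrho w=0\ \text{ in }\Omega,
\quad\text{for some }\lambda\ge0 .\label{eq:wave2}
\end{align}
\end{subequations}
Note that \eqref{eq:wave1} implies $\curl(\varrho w)=0$ in $\Omega$. The
requirement $w\in H^1_0$ comes from the dissipation in \eqref{eq:entropy}. An
inviscid acoustic mode need not satisfy it, because its tangential velocity can
jump at interfaces and slip at walls. We say that $\varrho$ is
\emph{non--trapping} if $w=0$ is its only standing wave.

In this section we prove the conclusions of Theorem~\ref{thm} under the
assumption that $\rho(t)$ is non--trapping for every $t\in(0,T)$.

\subsection{An estimate uniform in the frequency}

Let $\varrho$ be non--trapping. Choose solenoidal test fields $\varphi_j$ that
are $L^2$--dense among all such fields, and fields
$\chi_j\in C_c^\infty(\Omega;\R^d)$ that are dense in $H^1_0$. We claim that for
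every $\delta>0$ and every $B$ there is an integer $J$ such that
\begin{equation}\label{eq:obs}
\|w\|_{L^2(B)}\le\delta\|w\|_{H^1}
+J\sum_{j\le J}\Big(|\langle\varrho w,\varphi_j\rangle|
+\frac{|\langle\nabla\dv w+\lambda\varrho w,\chi_j\rangle|}{1+\lambda}\Big)
\end{equation}
for all $w\in H^1_0(\Omega;\mathbb C^d)$ and all $\lambda\ge0$.

Otherwise, for each $J$ there is a pair $(w_J,\lambda_J)$ that violates
\eqref{eq:obs}, with $\|w_J\|_{L^2(B)}=1$. Then $\|w_J\|_{H^1}\le1/\delta$, and
each term of the sum tends to zero as $J\to\infty$. Along a subsequence,
$w_J\rightharpoonup w$ in $H^1_0$ and $\lambda_J\to\lambda\in[0,\infty]$. By
Rellich's theorem, $\|w\|_{L^2(B)}=1$. If $\lambda=\infty$, we obtain
$\varrho w=0$. If $\lambda<\infty$, the real and imaginary parts of $w$ satisfy
\eqref{eq:wave}. In both cases $w=0$, which is a contradiction.

\subsection{Strong convergence of the velocity}

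Fix $\delta>0$, a ball $B$ and $t_0\in(0,T)$, and take $J$ from \eqref{eq:obs}
with $\varrho=\rho(t_0)$. Let $B'$ be a ball that contains the supports of
$\varphi_j$ and $\chi_j$ for $j\le J$. For $\zeta\in C_c^\infty(0,T)$ we set
\[
v_n=\zeta u_n,\qquad m_n=\zeta\rho_nu_n,\qquad z_n=\zeta Z_nu_n,\qquad
q_n=\zeta M_np_n .
\]
A hat denotes the unitary Fourier transform in time, $\tau$ is the dual
variable, and $\omega=M_n\tau$. The system \eqref{eq:acoustic} becomes
\[
i\omega\hat m_n+\nabla\hat q_n=M_n\hat G_n,\qquad
i\omega\hat q_n+\dv\hat z_n=M_n\hat h_n,
\]
with $G_n=\zeta F_n+\zeta'\rho_nu_n$ and $h_n=\zeta'M_np_n$. We eliminate
$\hat q_n$ in two ways:
\begin{equation}\label{eq:elim}
\langle\hat m_n,\varphi_j\rangle=\frac{\langle\hat G_n,\varphi_j\rangle}{i\tau},
\qquad
\frac{\langle\nabla\dv\hat z_n+\omega^2\hat m_n,\chi_j\rangle}{1+\omega^2}
=M_n\frac{\langle\nabla\hat h_n-i\omega\hat G_n,\chi_j\rangle}{1+\omega^2}.
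\end{equation}
By Sec.~\ref{sec:bounds} and Plancherel's theorem, the norms of the two right
hand sides in $L^2(|\tau|>K)$ are at most $C_\zeta/K$ and $C_\zeta M_n$,
respectively.

Next, we apply \eqref{eq:obs} with $w=\hat v_n(\tau)$ and $\lambda=\omega^2$. To
use \eqref{eq:elim}, we replace $\varrho\hat v_n$ by $\hat m_n$, and
$\nabla\dv\hat v_n$ by $\nabla\dv\hat z_n$. Both $1/(1+\lambda)$ and
$\lambda/(1+\lambda)$ are at most one, so the resulting error is bounded by
\[
J\sum_{j\le J}\Big(|\langle\hat m_n-\varrho\hat v_n,\varphi_j\rangle|
+|\langle\hat m_n-\varrho\hat v_n,\chi_j\rangle|
+|\langle\hat z_n-\hat v_n,\nabla\dv\chi_j\rangle|\Big).
\]
Here $m_n-\varrho v_n=(\rho_n-\rho)v_n+(\rho-\varrho)v_n$ and
$z_n-v_n=(Z_n-1)v_n$. By Plancherel's theorem, \eqref{eq:dual} and
\eqref{eq:Z}, the norm of the error in $L^2(\mathrm d\tau)$ is at most
\[
C_J\Big(o(1)+\sup_{t\in\operatorname{supp}\zeta}
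\|\rho(t)-\rho(t_0)\|_{L^2(B')}\Big)\|v_n\|_{L^2H^1},
\]
where $C_J$ does not depend on $\zeta$. Since $\rho$ is continuous in time,
there is an open interval $I\ni t_0$ such that this is at most
$\delta\|v_n\|_{L^2H^1}$ for $\zeta\in C_c^\infty(I)$ and large $n$. For such
$\zeta$ and $n$,
\begin{equation}\label{eq:high}
\Big(\int_{|\tau|>K}\|\hat v_n\|_{L^2(B)}^2\dd\tau\Big)^{1/2}
\le2\delta\|v_n\|_{L^2H^1}+C_{\zeta,J}\big(K^{-1}+M_n\big).
\end{equation}

We now turn to the low frequencies. The functions $\hat v_n(\tau)$ are bounded
in $H^1$ uniformly in $n$ and $\tau$, and for each $\tau$ they converge weakly
to the transform of $\zeta u$. By Rellich's theorem and dominated convergence,
they converge in $L^2(|\tau|\le K;L^2(B))$. We combine this with
\eqref{eq:high}, and let first $n$ and then $K$ tend to infinity:
\begin{equation}\label{eq:local}
\limsup_n\|\zeta(u_n-u)\|_{L^2((0,T)\times B)}
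\le2\delta\limsup_n\|\zeta u_n\|_{L^2H^1},\qquad\zeta\in C_c^\infty(I).
\end{equation}

The same inequality holds along any subsequence. Choose one along which
$\|u_n-u\|^2_{L^2(B)}\dd t$ and $\|u_n\|_{H^1}^2\dd t$ converge vaguely to
finite measures $\alpha_1$ and $\alpha_2$ on $(0,T)$. Then \eqref{eq:local}
gives $\alpha_1\le4\delta^2\alpha_2$ near every $t_0$, and thus on $(0,T)$. As
$\delta$ is arbitrary, $\alpha_1=0$. By \eqref{eq:L2}, intervals of length
$\epsilon$ at the two ends of $(0,T)$ contribute at most $C\epsilon+o(1)$ to
$\int\|u_n\|_2^2\dd t$. This proves \eqref{eq:strong}.

\subsection{The limit equations}

The continuity equation and $\dv u=0$ are already known. We test \eqref{eq:mom}
with a solenoidal field in $C_c^\infty([0,T)\times\Omega)$, which removes the
pressure. We saw in Sec.~\ref{sec:density} that $\rho_nu_n\to\rho u$ in
distributions. For the convective term we write
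\begin{equation}\label{eq:conv}
\rho_nu_n\otimes u_n-\rho u\otimes u
=(\rho_n-\rho)\,u_n\otimes u_n+\rho\,(u_n\otimes u_n-u\otimes u).
\end{equation}
After pairing with a test function, both terms tend to zero in $L^1(0,T)$. For
the first we use \eqref{eq:dual} and
$\|u_n\otimes u_n\|_{W^{1,3/2}(B)}\le C\|u_n\|_{H^1}^2$, and for the second we
use \eqref{eq:strong}. The remaining terms are linear. Hence $(\rho,u)$ solves
\eqref{eq:limit} with data $(\rho^0,m^0)$.

In \eqref{eq:ineq} we drop $\E_a$ and insert a smooth cutoff $0\le\psi\le1$ in
the kinetic energy. By \eqref{eq:conv}, the localized energy converges for
almost every $t$ along a subsequence. The dissipation is lower semicontinuous.
The work of $g$ converges because $\rho_nu_n$ is bounded in
$L^2(0,T;L^{6/5}(B))$ and so converges weakly there. Letting $\psi$ increase to
one gives \eqref{eq:limenergy}.

\section{Absence of standing waves}\label{sec:waves}

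It remains to show that the density \eqref{eq:rho} is non--trapping at all times
in cases (i)--(iv). We study the interfaces first, and then the behaviour at
infinity and at the walls.

\subsection{Interior interfaces}\label{sec:interfaces}

Let $\varrho\in\mathcal D$ be discrete, and let $w\in H^1(\Omega;\R^d)$ satisfy
$\curl(\varrho w)=0$ in $\Omega$. We prove that
\begin{equation}\label{eq:rigid}
\curl\big(\beta(\varrho)w\big)=0\ \text{ in }\Omega
\quad\text{for every bounded function }\beta .
\end{equation}

We use the renormalization formula of \cite{DL}: if $V\in W^{1,1}_{\rm loc}$,
$\varrho\in L^\infty$ and $\dv(\varrho V)=0$, then
\begin{equation}\label{eq:renorm}
\dv\big(\beta(\varrho)V\big)
=\big(\beta(\varrho)-\varrho\beta'(\varrho)\big)\dv V
\qquad\text{for all }\beta\in C^1(\R).
\end{equation}
For $i\ne j$ we take $V=w_je_i-w_ie_j$. Then $\dv(\varrho V)=0$ and
$\dv V=\partial_iw_j-\partial_jw_i$.

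Let $c$ be one of the values of $\varrho$. Choose $\beta_0\in C_c^1(\R)$ with
$\beta_0'(0)=1$, and set $\beta_k(s)=k^{-1}\beta_0(k(s-c))$. As $k\to\infty$,
the functions $\beta_k$ tend to zero uniformly, while $\beta_k'(\varrho)$ tends
boundedly to the indicator of $\{\varrho=c\}$. In the limit, \eqref{eq:renorm}
gives
\[
c\,1_{\{\varrho=c\}}\dv V=0 .
\]
Since $c>0$, and countably many such sets cover $\Omega$ up to a null set,
$\dv V=0$. Going back to \eqref{eq:renorm}, we obtain \eqref{eq:rigid} for
$\beta\in C^1$. On a countable set, any bounded function is a bounded pointwise
limit of $C^1$ functions, so \eqref{eq:rigid} holds in general.

In particular $\curl w=0$, and hence $\nabla\dv w=\Delta w$. We conclude that a
standing wave for a discrete density satisfies
\begin{equation}\label{eq:helm}
\Delta w+\lambda\varrho w=0,\qquad\curl w=0\qquad\text{in }\Omega .
\end{equation}
The density now appears only as a bounded potential.

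\subsection{Free space}\label{sec:free}

We use the following case of a theorem of Koch and Tataru \cite{KT}.
\begin{enumerate}
\item[(KT)] Let $Q$ be real, with $Q\in L^2(\R^3)$ if $d=3$, and
$Q\in L^{3/2}(\R^2)+L^q(\R^2)$ for some $1<q\le3/2$ if $d=2$. If
$f\in H^1(\R^d)$ solves $-\Delta f-Qf=Ef$ with $E>0$, then $f=0$.
\end{enumerate}
In case (ii), $\varrho=\rho(t)$ is discrete and $\varrho-\rho_\infty\in L^2$,
with $\rho_\infty\ge a$. By \eqref{eq:helm}, each component of a standing wave
solves
\[
-\Delta w_j-\lambda(\varrho-\rho_\infty)w_j=\lambda\rho_\infty w_j .
\]
If $\lambda>0$, (KT) gives $w=0$. If $\lambda=0$, then $w$ is harmonic and
square integrable, and it vanishes as well.

In case (i) the density need not be discrete, and \eqref{eq:helm} is not
available. The reduction to (KT) is longer, and we give it in
Appendix~\ref{app:plane}.

\subsection{Physical boundaries: no--slip walls}\label{sec:walls}

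We recall the unique continuation property \cite[Sec.~17.2]{Hormander}: if
$v\in H^2_{\rm loc}$ satisfies $|\Delta v|\le C|v|$ in a connected open set and
vanishes on a nonempty open subset, then $v=0$.

In case (iii), let $w$ be a standing wave for the discrete density
$\varrho=\rho(t)$. By \eqref{eq:helm} and elliptic regularity, $w$ is locally of
class $H^2$ in $\Omega\cup\Gamma$. We set $v=\xi\cdot w$, with $\xi$ from (W).
As $\nabla w$ is symmetric and $W$ is skew--symmetric,
\begin{equation}\label{eq:v}
\nabla v=(\xi\cdot\nabla)w+W^Tw,\qquad
\Delta v=\xi\cdot\Delta w=-\lambda\varrho v .
\end{equation}
The trace of $w$ on $\Gamma$ is zero, and $\xi\cdot\nabla$ is a tangential
derivative there. Thus both $v$ and $\nabla v$ have zero trace on $\Gamma$. The
extension of $v$ by zero is then of class $H^2$ in a small ball $B_1$ centred on
$\Gamma$, and it satisfies $|\Delta v|\le\lambda b|v|$ in the connected set
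$\Omega\cup B_1$. It vanishes in $B_1\setminus\overline\Omega$, so $v=0$.

The scalar product of the first identity in \eqref{eq:v} with $w$ now gives
$\xi\cdot\nabla|w|^2=0$. This holds in $\R^d$, because $w\in H^1_0(\Omega)$.
Therefore $|w|$ is invariant under the rigid flow of $\xi$. The two
possibilities in (W) are treated in turn.
\begin{enumerate}
\item If $\xi$ is a nonzero constant, $|w|$ is square integrable and invariant
under the translations along a line. Hence $w=0$.
\item Otherwise, suppose that $w\neq0$. By \eqref{eq:helm} and unique
continuation, the support of $w$ is $\overline\Omega$. This set is then
invariant under the flow of $\xi$, contrary to (W).
\end{enumerate}
We conclude that every discrete density is non--trapping when (W) holds.

\subsection{Generic densities in arbitrary domains}\label{sec:generic}

For $\ell\in\mathbb N$, let $B_\ell$ be the ball of radius $\ell$ about the
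origin. Let $\mathcal B_\ell$ be the set of $\varrho^0\in\mathcal D$ for which
there exist a solenoidal $u\in L^2(0,T;H^1_0)$, a time $t\in[0,T]$ and a field
$w\in H^1_0$ such that
\begin{equation}\label{eq:bad}
\|u\|_{L^2H^1}\le\ell,\quad\|w\|_{H^1}\le\ell,\quad\|w\|_{L^2(B_\ell)}\ge1,
\quad\curl\big((\mathcal T^u_t\varrho^0)\,w\big)=0\ \text{ in }\Omega .
\end{equation}
We define $\mathcal G=\mathcal D\setminus\bigcup_\ell\mathcal B_\ell$. If
$\rho^0\in\mathcal G$, then \eqref{eq:wave1} shows that $\rho(t)$ is
non--trapping for every $t$, whatever the limit velocity is. By Baire's theorem,
it is enough to prove that each $\mathcal B_\ell$ is closed and has empty
interior.

\subsubsection{The exceptional sets are closed}

Let $\varrho^0_k\in\mathcal B_\ell$ converge to $\varrho^0$, and let
$(u_k,t_k,w_k)$ satisfy \eqref{eq:bad} for $\varrho_k^0$. Along a subsequence,
\begin{equation}\label{eq:sub}
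u_k\rightharpoonup u,\qquad t_k\to t,\qquad
w_k\to w\ \text{ weakly in }H^1_0\text{ and strongly in every }L^2(B).
\end{equation}
By \eqref{eq:stab}, the uniformly bounded functions
$\mathcal T^{u_k}_{t_k}\varrho_k^0$ converge weakly to
$\mathcal T^u_t\varrho^0$. All the conditions in \eqref{eq:bad} pass to the
limit, so $\varrho^0\in\mathcal B_\ell$.

\subsubsection{The exceptional sets have empty interior}

Suppose that $\varrho^0$ is an interior point of $\mathcal B_\ell$. We divide
$\Omega$ into cells by the dyadic grid of side $2^{-k}$, and average $\varrho^0$
over each cell. We then change the averages by at most $2^{-k}$, within $[a,b]$,
so that different cells carry different values. The resulting discrete densities
$\varrho_k^0$ converge to $\varrho^0$, and so they lie in $\mathcal B_\ell$ for
large $k$. We take $(u_k,t_k,w_k)$ as before and assume \eqref{eq:sub}. In
particular $w\ne0$.

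Let $f\in C_c(\Omega)$, and let $f_k$ be its cellwise average. The value of
$\varrho^0_k$ identifies the cell, so $f_k=\beta_k(\varrho_k^0)$ with $\beta_k$
bounded. It follows that
$\mathcal T^{u_k}_{t_k}f_k=\beta_k(\mathcal T^{u_k}_{t_k}\varrho_k^0)$ in
$\Omega$, and \eqref{eq:rigid} gives
$\curl\big((\mathcal T^{u_k}_{t_k}f_k)w_k\big)=0$. We pass to the limit with
\eqref{eq:stab} and \eqref{eq:sub}:
\[
\curl\big((\mathcal T^u_tf)\,w\big)=0\quad\text{in }\Omega .
\]
The operator $\mathcal T^u_t$ is an isometry of $L^2(\Omega)$ onto itself. By
density, $\curl(Yw)=0$ for every $Y\in L^2(\Omega)$. Near any given point we
take first $Y=1$ and then $Y=x_i$, and find that the components of $w$ with
index $j\ne i$ vanish there. Since $i$ is arbitrary and $d\ge2$, we get $w=0$,
which is a contradiction.

\subsection{Final remarks}

The limit density is non--trapping at all times in each of the cases (i)--(iv).
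Together with Sec.~\ref{sec:acoustic}, this proves Theorem~\ref{thm}.

Case (iii) includes the Rayleigh--Taylor configuration of two fluids under
gravity in a closed box with no--slip walls. The interface may break up and mix
in any way, because the only information that we use from \eqref{eq:rho} is that
the density keeps its two values.

Some hypothesis is needed for \eqref{eq:strong}, since sound persists on the
torus when the density is constant \cite{LM}. Case (iv) shows that this
behaviour, and the extra force predicted in \cite{BDGL}, can occur only for a
meagre set of bounded initial densities. It makes no claim about any prescribed
smooth density.

\section{Summary and conclusions}

We have studied the low Mach number limit of global weak solutions with a
transported density contrast of order one. We wrote the compressible equations
in the variables of the artificial compressibility model, and obtained uniform
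bounds for both systems from the entropy. We then reduced the limit to a
stationary question, namely whether the limit density supports a standing wave
with finite viscous dissipation. The findings are:
\begin{enumerate}
\item In the plane, the limit is a weak solution of the incompressible NSE with
variable density for every initial density that is bounded above and below and
differs from a constant by an $L^{3/2}$ function.
\item For immiscible fluids the same holds in $\R^3$, with an $L^2$ density
perturbation, and in every domain that satisfies (W). No regularity of the
interfaces is needed.
\item In every domain, including the periodic box, it holds for a dense
$G_\delta$ set of initial densities.
\item In all these cases the velocity converges strongly along a subsequence,
locally in space, even for ill--prepared data.
\item The case of an arbitrary density in $\R^3$ remains open. By
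Sec.~\ref{sec:acoustic}, it would follow from the absence of nonzero solutions
of \eqref{eq:wave}.
\end{enumerate}

\appendix
\section{Standing waves in the plane for a general density}\label{app:plane}

Let $\Omega=\R^2$, let $\varrho\in\mathcal D$ satisfy
$\varrho-\rho_\infty\in L^{3/2}$, and let $w$ be a standing wave. We show that
$w=0$. After rescaling $\varrho$ and $\lambda$, we may take $\rho_\infty=1$.

If $\lambda=0$, then $\dv w$ is a square integrable constant, so it is zero.
Hence $w$ is an $L^2$ limit of solenoidal test fields, and \eqref{eq:wave1}
gives $\int\varrho|w|^2=0$.

If $\lambda>0$, we set $\phi=-\lambda^{-1}\dv w$. Then $\nabla\phi=\varrho w$,
so that
\begin{equation}\label{eq:phi}
\phi\in H^1(\R^2),\qquad-\dv(\varrho^{-1}\nabla\phi)=\lambda\phi .
\end{equation}
The local boundedness estimate \cite[Thm.~8.17]{GT}, applied on unit balls,
shows that $\phi$ is bounded. We now pass to isothermal coordinates that depend
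on the solution. This is a familiar device in planar unique continuation, see
\cite{Alessandrini,AIM}. The additional work is to control the new coordinates
at infinity. The facts on quasiconformal maps that we use can be found in
\cite[Chs.~3--5]{AIM}.

\subsection{The change of variables}

Let $n=\nabla\phi/|\nabla\phi|$, with $n=e_1$ where $\nabla\phi=0$, and define
\[
A=\varrho^{-1}n\otimes n+\varrho\,n^\perp\otimes n^\perp,\qquad
\nu=\frac{A_{22}-A_{11}-2iA_{12}}{2+\operatorname{tr}A}.
\]
Then $A\nabla\phi=\varrho^{-1}\nabla\phi$, $\det A=1$ and
$|\nu|=|\varrho-1|/(\varrho+1)$. Thus $\nu\in L^{3/2}$ and $\|\nu\|_\infty<1$.

We identify $\R^2$ with $\mathbb C$ and denote the Beurling transform by
$\mathcal S$. It is an isometry of $L^2$, it is bounded on $L^s$ for
$1<s<\infty$, and its norm tends to one as $s\to2$. Fix $s\in(2,3]$ with
$\|\nu\|_\infty\|\mathcal S\|_{L^s\to L^s}<1$. The Neumann series then defines
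\[
h=(I-\nu\mathcal S)^{-1}\nu\in L^2\cap L^s .
\]

Let $\Phi_k$ be the principal solution of the Beltrami equation with coefficient
$\nu1_{\{|x|<k\}}$, translated so that $\Phi_k(0)=0$. These maps are uniformly
quasiconformal. Their Neumann series show that $\bar\partial\Phi_k\to h$ and
$\partial\Phi_k-1\to\mathcal Sh$ in $L^2\cap L^s$. As $s>2$, they converge
locally uniformly to a map $\Phi$ with
\[
\bar\partial\Phi=h=\nu\,\partial\Phi,\qquad\partial\Phi=1+\mathcal Sh .
\]
This map is not constant, so it is a quasiconformal homeomorphism of the plane.
We write $J_\Phi=|\partial\Phi|^2(1-|\nu|^2)$ for its Jacobian and
$\Psi=\Phi^{-1}$ for its inverse.

With our choice of $\nu$, the Beltrami equation is equivalent to
$D\Phi\,A\,D\Phi^T=J_\Phi I$. Quasiconformal maps preserve $H^1_{\rm loc}$, and
the chain rule and the change of variables formula hold for them. Therefore
$f=\phi\circ\Psi$ has $\nabla f\in L^2$, and \eqref{eq:phi} becomes
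\begin{equation}\label{eq:f}
-\Delta f=\lambda J_\Psi f,\qquad\int J_\Psi f^2=\int\phi^2<\infty .
\end{equation}

\subsection{Decay of the Jacobian}

The inverse map solves $\bar\partial\Psi=\tilde\nu\,\partial\Psi$ with
$|\tilde\nu\circ\Phi|=|\nu|$, and
$(\partial\Psi)\circ\Phi=\overline{\partial\Phi}/J_\Phi$. Changing variables, we
find
\begin{align*}
\int|\tilde\nu|^{3/2}&=\int|\nu|^{3/2}J_\Phi
\le2\int|\nu|^{3/2}\big(1+|\mathcal Sh|^2\big)<\infty,\\
\int|\partial\Psi-1|^2&=\int\frac{|1-(1-|\nu|^2)\partial\Phi|^2}{1-|\nu|^2}
\le C\int\big(|\mathcal Sh|^2+|h|^2\big)<\infty .
\end{align*}
Hence $\tilde h=\bar\partial\Psi$ lies in $L^2$. The gradient of $\Psi(z)-z$ is
then square integrable, which gives $\partial\Psi=1+\mathcal S\tilde h$ and
\begin{equation}\label{eq:ht}
\tilde h=\tilde\nu+\tilde\nu\,\mathcal S\tilde h .
\end{equation}
The unique $L^2$ solution of \eqref{eq:ht} is given by the Neumann series, which
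also converges in $L^s$. Moreover, $\tilde\nu\in L^{3/2}\cap L^6$, so
\eqref{eq:ht} and H\"older's inequality give $\tilde h\in L^{3/2}$. Both
$\tilde h$ and $\mathcal S\tilde h$ therefore lie in $L^{3/2}\cap L^s$, and
\begin{equation}\label{eq:J}
J_\Psi-1=2\operatorname{Re}\mathcal S\tilde h+|\mathcal S\tilde h|^2-|\tilde h|^2
\in L^{3/2}+L^{s/2},\qquad1<\frac s2\le\frac32 .
\end{equation}

By \eqref{eq:J}, the set where $J_\Psi<1/2$ has finite measure. Since $f$ is
bounded, the second relation in \eqref{eq:f} gives $f\in L^2$, and so
$f\in H^1(\R^2)$. We can now apply (KT) to \eqref{eq:f}, with
$Q=\lambda(J_\Psi-1)$ and $E=\lambda$. It follows that $f=0$, and thus
$w=\varrho^{-1}\nabla\phi=0$.

\end{document}
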